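\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{indentfirst}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\title{\textbf{Flexibility of smooth submanifolds in $C^0$ contact geometry}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We work in contact manifolds of dimension $2n+1\geq5$. We prove a quantitative $h$-principle for embeddings of any compact manifold of dimension $k<n$, and show that any two homotopic embeddings of such a manifold differ by a contact homeomorphism. This flexibility persists up to codimension three. For $k\leq 2n-2$, two isotopic embeddings which contain no Legendrian disc differ by a contact homeomorphism, provided that $k\leq n+1$, or that they are real analytic, or generic. Both bounds on $k$ are sharp. As a consequence, a smooth image of a coisotropic submanifold under a contact homeomorphism is coisotropic.
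\end{abstract}

\tableofcontents

\section{Introduction}

By the contact analogue of the Eliashberg--Gromov theorem \cite{MS14}, contactomorphisms form a $C^0$-closed subgroup of the diffeomorphism group. A homeomorphism which is a uniform limit of contactomorphisms, all supported in one compact set, is called a \textit{contact homeomorphism}. It is a basic problem to decide when one smooth submanifold can be taken to another by such a map.

Throughout, $(Y,\xi=\ker\alpha)$ is a contact manifold of dimension $2n+1\geq5$, and $N$ is a compact manifold of dimension $k$, possibly with boundary. We fix a distance $d$ inducing the topology of $Y$ and write $\|g\|=d_{C^0}(g,\Id)$. Embeddings are smooth. The \textit{size} of a homotopy $F:N\times[0,1]\to Y$ is $\max_x\operatorname{diam}F(\{x\}\times[0,1])$.

Buhovsky and Opshtein introduced the quantitative $h$-principle in symplectic geometry, and used it to take a symplectic $2$-disc to an isotropic one by a symplectic homeomorphism \cite{BO16,BO21}. Stoki\'c \cite{St22} proved a contact version for subcritical isotropic discs and circles in open subsets of $\R^{2n+1}$. Our first result extends it to every $N$ and every $Y$, and to embeddings which need not be isotropic. A monomorphism $TN\to\xi$ is called \textit{isotropic} if $d\alpha$ vanishes on its image.

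\begin{thm}[Quantitative $h$-principle for subcritical embeddings]\label{T1}
Let $k<n$, and let $F$ be a homotopy of size less than $\eps$ between embeddings $u_0,u_1:N\to Y$. Assume one of the following.
\begin{enumerate}[label=(\alph*)]
\item The embeddings are isotropic, and $F$ is covered by a homotopy of isotropic monomorphisms from $du_0$ to $du_1$. Such a homotopy always exists if $N$ is a disc or if $3k\leq2n$.
\item There is a contact isotopy $\varphi^t$ with $\varphi^1\circ u_0=u_1$, such that $(\varphi^t\circ u_0)$ is homotopic to $F$ relative to $t=0,1$.
\end{enumerate}
Then there is a contact isotopy $\Psi^t$ with $\Psi^1\circ u_0=u_1$ and $\max_t\|\Psi^t\|<\eps$.
\end{thm}

Usher \cite{Us21} found contact homeomorphisms which make a transverse submanifold tangent to $\xi$ at a point. Stoki\'c \cite{St22} showed that a transverse knot or arc is the image of a suitable isotropic one under a contact homeomorphism. To our knowledge this has been the strongest result of its kind. We show that in subcritical dimensions contact homeomorphisms retain nothing of the position of a submanifold relative to $\xi$.

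\begin{thm}\label{T2}
Let $k<n$, and let $u_0,u_1:N\to Y$ be arbitrary embeddings joined by a homotopy of size less than $\eps$. Then there is a contact homeomorphism $h$ with $h\circ u_0=u_1$ and $\|h\|<\eps$.
\end{thm}

This fails for $k=n$, since Dimitroglou Rizell and Sullivan proved that closed Legendrians are rigid \cite{RS22a,RS22b}. It turns out that in dimension $n$, and well beyond it, Legendrians are the only source of rigidity. By a \textit{Legendrian disc} we mean an embedded $n$-disc tangent to $\xi$, however small. We write $X_u$ for the contact vector field with Hamiltonian $u$.

\begin{defn}
A submanifold has \textbf{finite type} if for each of its points $x$ there are smooth functions $u,v$ vanishing on it near $x$, and an integer $l\geq1$, such that $(X_u^{\,l}v)(x)\neq0$.
\end{defn}

The case $l=1$ means that the submanifold is not coisotropic at $x$. Thus contact submanifolds of positive codimension have finite type.

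\begin{thm}\label{T3}
Let $k\leq2n-2$, and let $u_0,u_1:N\to Y$ be isotopic embeddings.
\begin{enumerate}[label=(\alph*)]
\item Assume that $k\leq n+1$, or that $(Y,\xi)$, $u_0$ and $u_1$ are real analytic. Suppose that $u_0(N)$ contains no Legendrian disc. Then a contact homeomorphism $h$ with $h\circ u_0=u_1$ exists if and only if $u_1(N)$ contains no Legendrian disc.
\item Such an $h$ exists whenever $u_0(N)$ and $u_1(N)$ have finite type. This is the case for $C^\infty$-generic embeddings.
\end{enumerate}
\end{thm}

It suffices here that $u_0$ and $u_1$ be related by a compactly supported \textit{topological} isotopy of $Y$. Since $n\leq2n-2$, part (a) always includes $k=n$. Neither bound on $k$ can be improved.

\begin{prop}\label{sharp}
In each of the following cases there are two smoothly isotopic submanifolds without Legendrian discs, such that no contact homeomorphism takes one to the other:
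\begin{enumerate}[label=(\alph*)]
\item closed contact submanifolds of dimension $2n-1$ in a suitable closed $Y$, for every $n\geq2$;
\item smooth $k$-discs in the standard $\R^{2n+1}$, whenever $n+2\leq k\leq2n-2$.
\end{enumerate}
\end{prop}

Flexibility also yields a rigidity statement.

\begin{thm}\label{T4}
Let $C\subset Y$ be a coisotropic submanifold, not necessarily closed or properly embedded, and let $h$ be a contact homeomorphism. If $h(C)$ is a smooth submanifold, then it is coisotropic.
\end{thm}

This was known under assumptions on the conformal factors \cite{RZ,Us21} and for properly embedded Legendrians \cite{RS22b}. Asano, Ike, Kuo and Li \cite{AIKL} proved it by sheaf methods when $Y$ is a cosphere bundle. Like their theorem, it excludes the example proposed in \cite{St24}, in which its author has since reported a gap.

\begin{rem}
We do not classify submanifolds which contain Legendrian discs. For smooth submanifolds with $n+2\leq k\leq2n-2$ we give sufficient conditions for flexibility, but no characterization.
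\end{rem}

All the proofs use the notion of a \textit{flexible set}, near which Gray's stability theorem holds with arbitrarily $C^0$-small isotopies. Countable unions of compact flexible sets are flexible, and this lets us deal with arbitrarily degenerate tangencies to $\xi$. The basic examples are the compact nowhere dense subsets of contact submanifolds of codimension two. We treat them in the appendix, by adapting the proof of Gromov's $h$-principle for isocontact embeddings of open manifolds \cite{Gr86}, \cite[\S12.3]{EM02}. The idea of bounding $C^0$-norms by using a bounded number of isotopies with small disjoint supports comes from \cite{BO16}. The alternating construction in Section \ref{S5} is classical in the theory of topological embeddings, see \cite{Gl65}. Generic submanifolds are also known to be degenerate from the point of view of Hofer geometry \cite{Us14}.

\section{Preliminaries}

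Isotopies of $Y$ start at the identity and have compact support. ``Near'' a set means on a neighbourhood of it, independent of any parameters.

\subsection{Contact vector fields and coisotropic submanifolds}

The field $X_H$ is defined by $\alpha(X_H)=H$ and $(\iota_{X_H}d\alpha+dH)|_\xi=0$. In Darboux coordinates, $\alpha=dz-\sum p_idq_i$ and $X_{p_1}=-\partial_{q_1}$.

We call an isotopy of embeddings $v_\tau:N\to Y$ \textit{contact} over an open set $O\subset N$ if, locally on $O\times[0,1]$, we have $\partial_\tau v_\tau=X_{H_\tau}\circ v_\tau$ for some smooth $H_\tau$. Such local Hamiltonians can be glued by a partition of unity $\{\chi_i\}$, also in the presence of parameters. Indeed, if the vectors $X_{H_i}(y)$ coincide, then so do the numbers $H_i(y)$, and the terms containing $d\chi_i$ cancel in $X_{\sum\chi_iH_i}(y)$. Using $H=0$ where $v_\tau$ is stationary, we get the following.

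\begin{lemma}\label{ext}
If $v_\tau$ is contact over $N$ and stationary outside a closed set $C\subset N$, then it is induced by a contact isotopy supported in any given neighbourhood of $\bigcup_\tau v_\tau(C)$.
\end{lemma}

A submanifold $M$ is \textit{coisotropic} at $x$ if $T_xM$ contains the $d\alpha$-orthogonal of $T_xM\cap\xi_x$ in $\xi_x$. Equivalently, $(X_uv)(x)=0$ for all $u,v$ vanishing on $M$. It is classical that a hypersurface transverse to $\xi$ is locally $\{p_1=0\}$ in suitable Darboux coordinates. Hence:
\begin{equation}\label{normal}
\text{if $\operatorname{codim}M>0$ and $T_xM\neq\xi_x$, then $M\subset\{p_1=0\}$ in some Darboux chart at $x$.}
\end{equation}

\begin{lemma}\label{cois}
\begin{enumerate}[label=(\alph*)]
\item For smooth functions $u,v$, the set $\{u=v=0,\ X_uv\neq0\}$ is a contact submanifold of codimension two.
\item Every non-empty coisotropic submanifold $M$ contains a Legendrian disc.
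\end{enumerate}
\end{lemma}

\begin{proof}
(a) Along this set, $X_u$ and $X_v$ span a symplectic plane in $\xi$, whose orthogonal is $\xi\cap\ker du\cap\ker dv$.

(b) We use induction on the ambient dimension, starting with $\R$, where a Legendrian disc is a point. We may assume $\operatorname{codim}M>0$. As $\xi$ has no integral hypersurface, (\ref{normal}) applies at some point. The field $\partial_{q_1}$ is then tangent to $M$. So $M$ is locally the product of a $q_1$-interval and a coisotropic submanifold of a contact space of smaller dimension.
\end{proof}

\subsection{Fragmentation and smoothing of homeomorphisms}\label{S22}

For a compact subset $Z$ of a manifold there is a number $r$ with the following property: $Z$ has covers by $r$ open sets, each a finite disjoint union of arbitrarily small coordinate cubes. To see this, fix finitely many charts. In each of them take the open cubes of side $3\delta/2$ centred at points of a lattice of step $\delta$, and group them by the parities of their centres. We call these \textit{coloured covers}.

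We will use two facts about homeomorphisms.

\begin{enumerate}[label=(H\arabic*)]
\item (Edwards--Kirby \cite[Theorem 5.1 and the proof of Corollary 1.3]{EK71}.) Let $O_1,\ldots,O_r$ be an open cover of a compact set $Z\subset Y$. There is $\delta>0$ such that every homeomorphism $g$ supported in $Z$ with $\|g\|<\delta$ is a product $g_r\cdots g_1$ of homeomorphisms, with $g_i$ compactly supported in $O_i$.
\item For $m\geq5$, every compactly supported homeomorphism of an open $m$-cube is a uniform limit of time-one maps of smooth isotopies compactly supported in the cube.
\end{enumerate}

Approximation by compactly supported diffeomorphisms $f$ in (H2) is due to Munkres, Connell and Bing, see \cite[Lemma 2]{Mu14}. The isotopy hypothesis made there holds by the Alexander trick. To make $f$ smoothly isotopic to the identity, replace it by $f\circ f_c^{-1}$, where $f_c(x)=cf(x/c)$ and $c>0$ is small.

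\section{Flexible sets}

\subsection{Definition and first properties}

Let $\lambda=(s,t)$ range over $[0,1]^2$. A \textit{deformation} near a compact set $S$ is a smooth family $\xi_\lambda$ of contact structures on an open set $W\supset S$, with $\xi_\lambda=\xi$ for $t$ near $0$. Its \textit{support} is the closure in $W$ of the set where some $\xi_\lambda$ differs from $\xi$. It is \textit{trivial near} any set which misses the support.

A \textit{correction} in an open set $U\subset W$ is a smooth family $\theta_\lambda$ of diffeomorphisms, supported in one compact subset of $U$, with $\theta_\lambda=\Id$ for $t$ near $0$. Its \textit{size} is $\max_\lambda\|\theta_\lambda\|$. To \textit{apply} it is to replace $\xi_\lambda$ by $\theta_\lambda^*\xi_\lambda$.

\begin{defn}\label{flex}
A set $K\subset Y$ is \textbf{flexible} if the following holds for every compact $S\subset K$, every deformation near $S$, and every open $U\subset W$ containing the intersection of $S$ with the support: there are arbitrarily small corrections in $U$ which make the deformation trivial near $S$.
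\end{defn}

The condition on $U$ survives corrections in $U$. So we may apply several corrections in succession, and their sizes at most add up. Flexibility passes to subsets, and is preserved by contactomorphisms defined near $K$. In the next lemma $S$, $\xi_\lambda$ and $U$ are as in the definition.

\begin{lemma}\label{moser}
Let $S$ lie in a submanifold $M$ transverse to $\xi$, and suppose that $\xi_\lambda\cap TM=\xi\cap TM$ near $S$. Then arbitrarily small corrections in $U$ make the deformation trivial near $S$.
\end{lemma}

\begin{proof}
Near $S$, choose a vector field $e$ tangent to $M$ and transverse to $\xi$, and write $\xi_\lambda=\ker\alpha_\lambda$ with $\alpha_\lambda(e)=\alpha(e)$. Then $\dot\alpha_\lambda=\partial_t\alpha_\lambda$ vanishes on $TM$. In a tubular neighbourhood of $M$ put $H_\lambda(x,\nu)=-(\dot\alpha_\lambda)_x(\nu)$, where $\nu$ is a normal vector at $x\in M$. Both $H_\lambda$ and $\dot\alpha_\lambda+dH_\lambda$ vanish at points of $M$. Define a vector field $Z_\lambda$ by
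\[\alpha_\lambda(Z_\lambda)=H_\lambda,\qquad(\iota_{Z_\lambda}d\alpha_\lambda+\dot\alpha_\lambda+dH_\lambda)|_{\xi_\lambda}=0.\]
Then $\dot\alpha_\lambda+\mathcal L_{Z_\lambda}\alpha_\lambda$ is a multiple of $\alpha_\lambda$. The field $Z_\lambda$ vanishes on $M$, near $S\setminus U$, and for $t$ near $0$. Without changing it near $S$, cut it off inside $U$ and inside a thin neighbourhood of $M$. It becomes as small as we wish, and its flow in $t$ is the required correction.
\end{proof}

\begin{lemma}\label{sum}
A countable union of compact flexible sets $K_i$ is flexible.
\end{lemma}

\begin{proof}
Fix $S\subset\bigcup K_i$, a deformation, $U$, and $\eps>0$. Call a compact subset of $S$ \textit{good} if some correction in $U$ of size less than $\eps$ makes the deformation trivial near it. If the intersection of a chain of compact subsets is good, then by compactness so is some member of the chain. Hence, if $S$ is not good, Zorn's lemma gives a minimal compact $S'\subset S$ which is not good. It is non-empty. By Baire's theorem there is a non-empty relatively open $O\subset S'$ with $\overline O\subset K_i$ for some $i$.

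By minimality $S'\setminus O$ is good. After applying the corresponding correction, the support meets $\overline O$ inside $U'=U\setminus(S'\setminus O)$. An arbitrarily small correction in $U'$ now makes the deformation trivial near $\overline O$, and keeps it trivial near $S'\setminus O$. So $S'$ is good, a contradiction.
\end{proof}

\begin{prop}\label{base}
A compact nowhere dense subset of a contact submanifold of codimension two is flexible.
\end{prop}

The proof is in the appendix.

\subsection{Squeezing along characteristics}

Write the points of $\Sigma=\{p_1=0\}\subset\R^{2n+1}$ as $(q,y)$, with $q=q_1$ and $y\in\R^{2n-1}$. The form $\alpha|_{T\Sigma}$ is the standard contact form in the variables $y$. So every graph $\{q=f(y)\}\subset\Sigma$ is a contact submanifold of codimension two in $\R^{2n+1}$.

\begin{lemma}\label{squeeze}
Let $K\subset\Sigma$ be compact, with nowhere dense projection to $\R^{2n-1}$. For a compact interval $J$ of positive length put $K_J=\{y\mid J\times\{y\}\subset K\}$. If all the sets $J\times K_J$ are flexible, then so is $K$.
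\end{lemma}

\begin{proof}
The hypotheses pass to compact subsets, so we may take $S=K$ in Definition \ref{flex}. Choose an open $U_1\Subset U$ containing the intersection of $K$ with the support. Let $\delta$ be so small that the closed Euclidean $\delta$-neighbourhood of $K$ lies in $W$ and meets the support only inside $U_1$, and that of $\overline{U_1}$ lies in $U$. From now on $J$ ranges over the intervals $[i\delta,(i+1)\delta]$, $i\in\mathbb Z$, of which only finitely many matter.

By Lemma \ref{sum}, a small correction in $U_1$ makes the deformation trivial near $\bigcup J\times K_J$. It is then trivial near $\bigcup J\times\overline{O_J}$, for small open neighbourhoods $O_J$ of $K_J$. Let $B_J$ be the compact set of those $y\notin O_J$ for which $J\times\{y\}$ meets both $K$ and $\overline{U_1}$. None of these segments is contained in $K$. A partition of unity therefore gives a smooth function $m_J\geq0$, supported in $(\mathring J\times\R^{2n-1})\setminus K$, with $\int_Jm_J(q,y)\,dq=\delta$ for $y$ near $B_J$. Put
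\[G_J(q,y)=\min J+\int_{\min J}^qm_J(q',y)\,dq',\]
\[K'=\bigcup_J\big\{(G_J(q,y),y)\mid(q,y)\in K\cap(J\times B_J)\big\}.\]
Near $K$ the function $G_J$ is locally independent of $q$. Thus $K'$ is a finite union of compact subsets of graphs, and they are nowhere dense in these graphs by the assumption on the projection. By Proposition \ref{base} and Lemma \ref{sum}, $K'$ is flexible. Apply a small correction in $U_1\setminus\bigcup J\times\overline{O_J}$ which makes the deformation trivial near $K'$. The deformation is still trivial near every segment $J\times\{y\}$ which meets $K$ and has $y\notin B_J$.

The non-decreasing surjections $G_J(\cdot,y):J\to J$ can be uniformly approximated, smoothly in $y$, by diffeomorphisms equal to the identity near $\partial J$. Interpolate linearly with the identity and cut off in $y$ and $p_1$. This gives an isotopy $\sigma_\tau$ supported in $U$, which changes only $q$ and preserves each $J$. If the approximation is close, $\sigma_1(K)$ misses the support of the deformation.

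Choose $t_1>0$ such that $\xi_\lambda=\xi$ for $t\leq t_1$, and a function $\tau(t)\in[0,1]$ equal to $0$ near $0$ and to $1$ for $t\geq t_1$. Apply the correction $\sigma_{\tau(t)}$, which moves points by at most $\delta$. It preserves $\Sigma$ and $\alpha|_{T\Sigma}$, so now $\xi_\lambda\cap T\Sigma=\xi\cap T\Sigma$ near $K$. Lemma \ref{moser} finishes the proof.
\end{proof}

\subsection{Submanifolds of codimension at least three}

\begin{prop}\label{crit}
A compact submanifold $N\subset Y$ of dimension $k\leq2n-2$ is flexible in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $N$ has finite type;
\item $(Y,\xi)$ and $N$ are real analytic, and $N$ contains no Legendrian disc;
\item $k\leq n+1$, and $N$ contains no Legendrian disc.
\end{enumerate}
In particular $N$ is flexible if $k<n$. Moreover, a generic embedding of $N$ has finite type.
\end{prop}

\begin{proof}
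(a) Let $u,v$ vanish on $N$ near $x$, with $X_u^{\,l}v(x)\neq0$. Then a neighbourhood of $x$ in $N$ is covered by the sets
\[V_j=\{u=0,\ X_u^{\,j-1}v=0,\ X_u^{\,j}v\neq0\},\qquad1\leq j\leq l.\]
They are contact submanifolds of codimension two by Lemma \ref{cois}. Each $N\cap V_j$ is a countable union of compact sets, which are nowhere dense in $V_j$ as $k<2n-1$. Apply Proposition \ref{base} and Lemma \ref{sum}.

(b) We show by induction on dimension that every analytic submanifold $M\subset N$ without boundary is a countable union of compact flexible sets. Applied to the interior and the boundary of $N$, this gives (b). The claim is local, so let $M$ be connected and defined by independent analytic functions $u_i$. By Lemma \ref{cois}(b), some $w=X_{u_i}u_j|_M$ is not identically zero. The argument of (a) applies to $\{w\neq0\}$. By analyticity, $\{w=0\}$ is covered by the countably many analytic hypersurfaces $\{\partial^\gamma w=0,\ d\partial^\gamma w\neq0\}$ of $M$, and to these the induction hypothesis applies.

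(c) We prove the following by descending induction on $j\in\{0,\ldots,n\}$. Together with Lemma \ref{sum}, the case $j=0$ gives (c).

\smallskip
\textit{Let $m=n-j$. Let $T$ be a compact subset of a submanifold $M\subset\R^{2m+1}$ with $\dim M\leq k-j$, and assume that $T$ contains no Legendrian disc of $\R^{2m+1}$. Then for every compact box $Q$ in the zero section of $T^*\R^j$, the set $T\times Q\subset\R^{2m+1}\times T^*\R^j=\R^{2n+1}$ is flexible.}
\smallskip

If $m=0$, a Legendrian disc is a point, so $T$ is empty. Let $m\geq1$. Then $\dim M\leq m+1\leq2m$. By Lemma \ref{sum} we may split $T$ into countably many compact pieces. At a point where $T_xM=\xi_x$, the form $\alpha|_{TM}$ vanishes and its exterior derivative does not. So such points lie locally on a hypersurface of $M$, and for them we replace $M$ by this hypersurface. We may thus assume $T_xM\neq\xi_x$ everywhere.

A local contactomorphism $\varphi$ of $\R^{2m+1}$ with $\varphi^*\alpha=f\alpha$ lifts to the contactomorphism $(x,q',p')\mapsto(\varphi(x),q',f(x)p')$, which takes $T\times Q$ to $\varphi(T)\times Q$. By (\ref{normal}) we may therefore assume $M\subset\{p_1=0\}$.

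We check the hypotheses of Lemma \ref{squeeze} for $K=T\times Q$. Its projection is compact and has measure zero, because $\dim M+j\leq2n-2$. Next, $K_J=T_J\times Q$, where $T_J=\{y\in\R^{2m-1}\mid J\times\{y\}\subset T\}$. The set $T_J$ contains no Legendrian disc, since its product with $J$ would give one in $T$. For $a\in\mathring J$, the field $\partial_{q_1}$ is tangent to $M$ along $\{a\}\times T_J$. So near this set $M\cap\{q_1=a\}$ is a submanifold of dimension at most $k-j-1$. By induction $J\times T_J\times Q$ is flexible, as required.

It remains to prove genericity. Write $N$ locally as a graph $y=f(x)$, and put $u_i=y_i-f_i(x)$. At a point of $N$ the fields $X_{u_1},X_{u_2}$ cannot both vanish. Say $X=X_{u_1}\neq0$. If finite type fails at this point, then $X$ is tangent to $N$, so its $x$-component $X'$ is non-zero, and $X^lu_2=0$ for all $l\geq1$. Now $X^lu_2$ equals $-D^lf_2(X',\ldots,X')$ plus terms involving $f_2$ only through derivatives of order less than $l$. Hence the equations with $1\leq l\leq k+1$ define a submanifold of codimension $k+1$ in the open subset $\{X'\neq0\}$ of the space of $(k+1)$-jets. By Thom's transversality theorem, applied in countably many charts, a generic embedding avoids all these submanifolds.
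\end{proof}

\section{Contact quantitative $h$-principle for subcritical embeddings}

In this section $k<n$. We prove Theorem \ref{T1}.

\subsection{The isotropic case}

We first reduce (a) to (b). By general position we may assume that $F_t=F(\cdot,t)$ is an isotopy. The space of monomorphisms $\R^k\to\R^{2n+1}$ is $(2n-k)$-connected, and $k+1\leq2n-k$. So $(dF_t)$ is homotopic to the given family of isotropic monomorphisms, through monomorphisms covering $F_t$ and relative to $t=0,1$. In this situation Gromov's $h$-principle \cite[Theorem 12.4.1]{EM02} says that $F_t$ can be $C^0$-approximated, relative to $t=0,1$, by an isotopy of isotropic embeddings. That isotopy extends to a contact isotopy \cite[Theorem 2.6.2]{Ge08}, so (b) holds.

The space of isotropic monomorphisms $\R^k\to\R^{2n}$ retracts onto $U(n)/U(n-k)$, which is $2(n-k)$-connected. The obstructions to the homotopy in (a) lie in $H^j(N;\pi_j(U(n)/U(n-k)))$. They vanish if $N$ is a disc or if $k\leq2(n-k)$.

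\subsection{A neighbourhood of the homotopy}\label{tube}

This subsection applies to any two embeddings. Fix $\eps'<\eps$ larger than the size of $F$. Contact vector fields span every tangent space. So by parametric transversality we can move $u_0(N)$ off $u_1(N)$ by an arbitrarily small contact isotopy, and we do so. As $2(k+1)<2n+1$, we may then perturb $F$ relative to $t=0,1$ to an embedding of $N\times[0,1]$, still of size less than $\eps'$.

Fix a distance on $N$. The map $F(x,t)\mapsto x$ extends to a continuous map $\rho:\mathcal T\to N$ on a relatively compact open neighbourhood $\mathcal T$ of the image of $F$. After shrinking $\mathcal T$, there is $\delta>0$ such that $d(\rho(y),\rho(y'))<\delta$ implies $d(y,y')<\eps'$. Take a coloured cover $O_1,\ldots,O_r$ of $N$ whose cubes have diameter less than $\delta/r$, and put $\mathcal T_i=\rho^{-1}(O_i)$. An isotopy supported in $\mathcal T_i$ changes $\rho$ by less than $\delta/r$. Hence:
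\begin{equation}\label{bound}
\text{a concatenation of $r$ isotopies supported in $\mathcal T_1,\ldots,\mathcal T_r$ moves points by less than $\eps'$.}
\end{equation}

\subsection{Fragmenting the isotopy}

\begin{lemma}\label{rel}
Let $w_\lambda:N\to Y$, $\lambda=(s,t)\in[0,1]^2$, be a smooth family of maps, independent of $t$ for $t$ near $0$, such that $s\mapsto w_{(s,0)}$ is a contact isotopy of embeddings. Let $A\subset N$ be closed. Suppose that near $A$ all $w_\lambda$ are embeddings, and $\partial_tw_\lambda$ is locally induced by smooth families of contact vector fields. Then $w_\lambda$ can be $C^0$-approximated by a family of embeddings $w'_\lambda$, equal to $w_\lambda$ near $A$ and for $t=0$, such that every smooth path in the square gives a contact isotopy of embeddings.
\end{lemma}

\begin{proof}
Since $2k+2<2n+1$, a generic perturbation away from $A$ and from $t=0$ makes all $w_\lambda$ embeddings. Extend $w_{(s,0)}$ to a contact isotopy $\psi_{(s,0)}$ of $Y$. Extend $\partial_tw_\lambda$ to compactly supported vector fields which vanish for $t$ near $0$ and are contact near $w_\lambda(A)$. Integrating in $t$, we get diffeomorphisms $\psi_\lambda$ with $\psi_\lambda\circ w_0=w_\lambda$, where $w_0=w_{(0,0)}$. The deformation $\psi_\lambda^*\xi$ is trivial near $w_0(A)$. By Proposition \ref{crit} there is an arbitrarily small correction $\theta_\lambda$ in $Y\setminus w_0(A)$ such that $\psi_\lambda\theta_\lambda$ preserves $\xi$ near $w_0(N)$. Put $w'_\lambda=\psi_\lambda\theta_\lambda w_0$.
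\end{proof}

Choose closed sets $C_i,D_i\subset N$ and smooth functions $\chi_i:N\to[0,1]$ such that the $C_i$ cover $N$, $\chi_i=1$ near $C_i$, $\chi_i=0$ near $D_i$, and $\overline{N\setminus D_i}\subset O_i$. Let $\eta>0$ be so small that $d(C_i,D_i)>2\eta$ and the $\eta$-neighbourhood of $\overline{N\setminus D_i}$ lies in $O_i$. Call a map $v:N\to\mathcal T$ \textit{vertical} if $d(\rho(v(x)),x)<\eta$ for all $x$. This is a $C^0$-open condition. Put $A_i=C_1\cup\cdots\cup C_i$.

\begin{claim}
Assume (b). For each $0\leq i\leq r$ there are contact isotopies $\Psi_1^t,\ldots,\Psi_i^t$, supported in $\mathcal T_1,\ldots,\mathcal T_i$, and a contact isotopy of vertical embeddings $v_\tau$ from $\Psi_i^1\cdots\Psi_1^1u_0$ to $u_1$ which is stationary near $A_i$.
\end{claim}

\begin{proof}
For $i=0$, (b) gives a family $w_\lambda$ equal to $\varphi^s u_0$ for $t$ near $0$, to $F_s$ for $t=1$, and to $u_0$, $u_1$ for $s=0$, $1$. Apply Lemma \ref{rel} with $A=\emptyset$, and restrict $w'_\lambda$ to the path
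\[\Gamma:\quad(0,0)\to(0,1)\to(1,1)\to(1,0)\]
along three sides of the square.

Now let $v_\tau$ be given for $i-1$. Choose a smooth map $\lambda\mapsto(a,b)\in[0,1]^2$ with the following properties. It equals $(s,s)$ for $t$ near $0$ and for $s=0,1$. Along $t=1$ we have $b=0$ for $s\leq\frac12$ and $a=1$ for $s\geq\frac12$. Define vertical maps
\[w_\lambda(x)=v_{a\chi_i(x)+b(1-\chi_i(x))}(x).\]
They equal $v_a$ near $C_i$, $v_b$ near $D_i$, and every $v_\tau$ near $A_{i-1}$. By verticality, points near $C_i$ and points near $D_i$ have different images. So Lemma \ref{rel} applies with $A=A_{i-1}\cup C_i\cup D_i$, and gives vertical embeddings $w'_\lambda$.

Along $\Gamma$ they form a contact isotopy from $v_0$ to $u_1$. Cut it at $\lambda=(\frac12,1)$. On the first half $b=0$, so this half is stationary near $D_i$. By verticality and Lemma \ref{ext} it is induced by a contact isotopy $\Psi_i^t$ supported in $\mathcal T_i$. On the second half $a=1$, so that half is stationary near $A_{i-1}\cup C_i$. We take it as the new $v_\tau$.
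\end{proof}

Since $A_r=N$, we get $\Psi_r^1\cdots\Psi_1^1u_0=u_1$. Theorem \ref{T1} follows from (\ref{bound}).\qed

\section{Taking one embedding to another by a contact homeomorphism}\label{S5}

\subsection{Approximation on a flexible set}

\begin{lemma}\label{approx}
Let $g=g_r\cdots g_1$, where $g_i$ is a homeomorphism compactly supported in an open set $O_i\subset Y$. For each $i$ assume that $g_i$ is the time-one map of a smooth isotopy supported in $O_i$, or that $O_i$ is a finite disjoint union of coordinate cubes. Let $K$ be compact and flexible, and let $\eta>0$. Then there are contact isotopies $\varphi_i^t$ supported in $O_i$, and a homeomorphism $\theta$ compactly supported in $\bigcup O_i$, such that
\[\|\theta\|<\eta,\qquad\varphi_r^1\cdots\varphi_1^1=\theta g\ \text{ on }K.\]
\end{lemma}

\begin{proof}
Let $r=1$. By (H2) we may assume $g=\psi^1$ for a smooth isotopy $\psi^t$ supported in $O_1$ and stationary near $t=0$. Flexibility, applied to the deformation $(\psi^t)^*\xi$, gives an arbitrarily small isotopy $\theta^t$ in $O_1$ such that $\psi^t\theta^t$ preserves $\xi$ near $K$. Let $Z_t$ generate $\psi^t\theta^t$. The contact isotopy with Hamiltonian $\alpha(Z_t)$ is supported in $O_1$ and agrees with $\psi^t\theta^t$ near $K$. Take $\theta=g\theta^1g^{-1}$.

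For $r>1$, by induction we have $\varphi:=\varphi^1_{r-1}\cdots\varphi^1_1=\theta'g_{r-1}\cdots g_1$ on $K$. The case $r=1$, for the flexible set $\varphi(K)$, gives $\varphi_r^1=\theta''g_r$ on $\varphi(K)$. Take $\theta=\theta''g_r\theta'g_r^{-1}$, which is small if $\theta'$ and $\theta''$ are small enough.
\end{proof}

\begin{lemma}\label{small}
Let $Z$ be a compact subset of an open set $U$, and let $\eps>0$. There are $\delta>0$ and a compact set $Z'\subset U$ with the following property. Let $K$ be compact and flexible, let $g$ be a homeomorphism supported in $Z$ with $\|g\|<\delta$, and let $\eta>0$. Then there are a contactomorphism $\varphi$ and a homeomorphism $\theta$, both supported in $Z'$, with $\|\varphi\|<\eps$, $\|\theta\|<\eta$ and $\varphi=\theta g$ on $K$.
\end{lemma}

\begin{proof}
Take a coloured cover $O_1,\ldots,O_r\Subset U$ of $Z$ whose cubes have diameter less than $\eps/r$. Let $Z'=\bigcup\overline{O_i}$, take $\delta$ from (H1), and apply Lemma \ref{approx}.
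\end{proof}

\subsection{Passing to the limit}

Iterating Lemma \ref{small} for one set gives a limit which need not be injective. We avoid this by moving the source and the target in turn.

\begin{prop}\label{limit}
Let $K$ be compact, and let $\psi$ be a homeomorphism supported in a compact set $Z$. Assume that both $K$ and $\psi(K)$ are flexible.
\begin{enumerate}[label=(\alph*)]
\item For each $\eps>0$ there is $\delta=\delta(Z,\eps)>0$ such that, if $\|\psi\|<\delta$, then $\psi$ agrees on $K$ with a contact homeomorphism $h$ satisfying $\|h\|<\eps$.
\item If $\psi$ is the end of a compactly supported topological isotopy, then it agrees on $K$ with a contact homeomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Fix a relatively compact open set $U\supset Z$. Put $f_0=\Id|_K$, $f_1=\psi|_K$, $\theta_0=\psi$ and $Z_0=Z$. We construct contactomorphisms $\varphi_i$ supported in $U$, homeomorphisms $\theta_i$ supported in compact sets $Z_i\subset U$, and maps $f_i:K\to Y$ such that
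\[f_{i+1}=\theta_if_i,\qquad f_{i+2}=\varphi_if_i.\]
All the sets $f_i(K)$ are then flexible. Write $\Phi_i=\varphi_i\Phi_{i-2}$, with $\Phi_{-2}=\Phi_{-1}=\Id$.

As soon as $\Phi_{i-2}$ is known, choose $\eps_i<2^{-i-2}\eps$ such that
\[\|\varphi\|<\eps_i\quad\Longrightarrow\quad d_{C^0}(\Phi_{i-2}^{-1}\varphi^{-1},\Phi_{i-2}^{-1})<2^{-i}.\]
Let $\delta_i<2^{-i}$ and $Z_{i+1}$ be given by Lemma \ref{small} for $Z_i$ and $\eps_i$. Put $\delta=\delta_0$.

At step $i$ we know $\varphi_0,\ldots,\varphi_{i-1}$ and $\theta_i$, with $\|\theta_i\|<\delta_i$. In particular $\eps_{i+1}$ and $\delta_{i+1}$ are already determined. Apply Lemma \ref{small} to $f_i(K)$, with $g=\theta_i$ and $\eta=\delta_{i+1}$. It gives $\varphi_i$ and $\theta_{i+1}$ with $\|\varphi_i\|<\eps_i$, $\|\theta_{i+1}\|<\delta_{i+1}$ and $\varphi_if_i=\theta_{i+1}f_{i+1}$. This completes the step.

The sequences $\Phi_{2j}$, $\Phi_{2j+1}$ and their inverses are uniformly Cauchy. So they converge to homeomorphisms $\Phi$ and $\Phi'$. Since $\|\theta_i\|\to0$, we have $\Phi=\Phi'\psi$ on $K$. Then $h=(\Phi')^{-1}\Phi=\lim\Phi_{2j+1}^{-1}\Phi_{2j}$ is a contact homeomorphism, and $\|h\|\leq\sum\eps_i<\eps$.

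(b) Subdividing the isotopy and using (H1), write $\psi$ as a product to which Lemma \ref{approx} applies. We get a contactomorphism $\varphi$ equal to $\theta\psi$ on $K$, where $\theta$ is arbitrarily small and supported in a fixed compact set. Apply (a) to $\varphi(K)$ and $\theta^{-1}$, and compose with $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We use the setting of Section \ref{tube}. Let $\{\kappa_i\}$ be a partition of unity subordinate to $\{O_i\}$. Since $F$ is an embedding,
\[x\mapsto F\big(x,\ \kappa_1(x)+\cdots+\kappa_{i-1}(x)+\tau\kappa_i(x)\big),\qquad\tau\in[0,1],\]
is an isotopy of embeddings. It extends to a smooth isotopy $g_i^\tau$ supported in $\mathcal T_i$, and $g_r^1\cdots g_1^1u_0=u_1$. Both $u_0(N)$ and $u_1(N)$ are flexible. Lemma \ref{approx} and (\ref{bound}) give a contactomorphism $\varphi$ with $\|\varphi\|\leq\eps'$ and $\varphi u_0=\theta u_1$, where $\theta$ is arbitrarily small and supported in $\overline{\mathcal T}$. By Proposition \ref{limit}(a), a contact homeomorphism of norm less than $(\eps-\eps')/2$ takes $\varphi u_0$ to $u_1$. The initial displacement of $u_0$ can also be taken smaller than $(\eps-\eps')/2$, and $h$ is the composition of these three maps.
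\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The existence of $h$ and the genericity statement follow from Propositions \ref{crit} and \ref{limit}(b). For the converse in (a), suppose that $h\circ u_0=u_1$ and that $u_1(N)$ contains a Legendrian disc. The contact homeomorphism $h^{-1}$ takes this disc into the flexible set $u_0(N)$. This contradicts Proposition \ref{rigid} below.
\end{proof}

\section{$C^0$ rigidity and the limits of flexibility}

\subsection{Legendrian and coisotropic submanifolds}

By Chekanov's theorem \cite{Ch96}, a Legendrian in $J^1\mathbb T^n$ which is contact isotopic to the zero section $L$ has a generating function quadratic at infinity. Consequently it meets $\{p=df(q)\}$ for every smooth function $f$ on the torus $\mathbb T^n$.

\begin{prop}\label{rigid}
Let $h$ be a homeomorphism of $Y$ which is a locally uniform limit of contactomorphisms $\varphi_i$, and let $D$ be a Legendrian disc. Then $h(D)$ is not flexible.
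\end{prop}

\begin{proof}
Take small neighbourhoods $U_0\Subset U_1\Subset U$ of an interior point of $D$. Identify $U$ with an open subset of $J^1\mathbb T^n$ so that $D\cap U=L\cap U$. Choose a closed arc $I\subset S^1$ with $I^n\subset L\cap U_0$, and a function $\chi\geq0$ supported in $L\cap U_0$ and equal to $1$ on $I^n$. Let $f(q)=\sum f_0(q_i)$, where $f_0'>0$ outside $I$. For $b>\max|f_0'|$ the form $df+b\chi\,dq_1$ has no zeros. Indeed, at a zero we would have $q_2,\ldots,q_n\in I$, and then the first component is positive. So for $c>0$ the submanifold
\[L'=\{p=-cb\chi\,dq_1,\ z=0\}\]
misses $\{p=c\,df\}$. For small $c$ we have $L'=\psi^1(L)$, where $\psi^t$ is a smooth isotopy supported in $U_0$.

Suppose that $h(D)$ is flexible. Note that $\varphi_i^{-1}\to h^{-1}$ locally uniformly. Fix $i$ so large that $g^t=\varphi_i\psi^t\varphi_i^{-1}$ is supported in $h(U_1)$ and $h^{-1}g^1h$ is close to $\psi^1$. Lemma \ref{approx} gives a contact isotopy $\kappa^t$ supported in $h(U_1)$, with $\kappa^1$ as close to $g^1$ on $h(D)$ as we wish. For large $j$ the contact isotopy $\varphi_j^{-1}\kappa^t\varphi_j$ is supported in $U$, and its time-one map is close to $h^{-1}\kappa^1h$. That map is thus as close to $\psi^1$ on $D$ as we wish. Viewed in $J^1\mathbb T^n$, this isotopy moves $L$ off $\{p=c\,df\}$, contradicting Chekanov's theorem.
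\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Suppose that $h(C)$ is not coisotropic at $h(x)$. By Lemma \ref{cois}(a), near $h(x)$ it lies in a contact submanifold $V$ of codimension two. By Lemma \ref{cois}(b) there is a Legendrian disc $D\subset C$ so close to $x$ that $h(D)\subset V$. Since $n<2n-1$, invariance of domain shows that $h(D)$ is nowhere dense in $V$. Then Propositions \ref{base} and \ref{rigid} contradict each other.
\end{proof}

\subsection{Proof of Proposition \ref{sharp}}

(a) Let $(Y,\xi)$ be the contact open book with page $D^*S^n$ whose monodromy is the left-handed Dehn twist. It is overtwisted \cite{CMP}. Let $B$ be the binding.

We first recall why $Y\setminus B$ is not overtwisted. The Reeb flow of the standard contact form of the open book turns around $B$ with angular speed bounded away from zero. It identifies the infinite cyclic cover of $Y\setminus B$ with $(P\times\R,\alpha|_P+dz)$, where the open page $P$ is exhausted by Liouville domains $P_0$. Every compact subset of this cover embeds in the boundary of a Liouville domain $P_0\times D^2(R)$, for large $P_0$ and $R$. Such a boundary is not overtwisted \cite{Ni06,BEM}, while an overtwisted disc in $Y\setminus B$ would lift to the cover.

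By the existence theorem of \cite{BEM}, we can change $\xi$ inside a ball disjoint from $B$, within its homotopy class of almost contact structures, to a contact structure $\xi'$ which is overtwisted in that ball. Homotopic overtwisted structures on a closed manifold are isotopic \cite{BEM}. So $\xi'=\psi^*\xi$ with $\psi$ smoothly isotopic to the identity. Then $B'=\psi(B)$ is a contact submanifold of $(Y,\xi)$, disjoint from an overtwisted disc $\Delta$. Isotropic submanifolds of $B$ and $B'$ have dimension at most $n-1$, so neither contains a Legendrian disc. If $h=\lim\varphi_i$ took $B$ to $B'$, then $\varphi_i^{-1}(\Delta)$ would be an overtwisted disc in $Y\setminus B$ for large $i$, a contradiction.

(b) Let $f\in C^1(\R)$ have nowhere differentiable derivative. The homeomorphism $h_0$ of $\R^{2n+1}$ which adds $f'(q_1)$ to $p_1$ and $f(q_1)$ to $z$ is a locally uniform limit of contactomorphisms. Let $G(q_1,p_1,z)$ be a smooth function with zero set $\{p_1=f'(q_1),\ z=f(q_1)\}$. Put $c=2n+1-k$, so that $3\leq c\leq n-1$, and consider the $k$-dimensional submanifold
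\[M=\{p_2=0,\quad p_3=q_2G,\quad p_4=\cdots=p_{c+1}=0\}.\]
It contains $h_0(\{p=0,z=0\})$.

Suppose that $M$ contains a Legendrian disc $D$. Since $D$ is coisotropic, $G=X_{p_2}(p_3-q_2G)$ vanishes on it. So $p_1=f'(q_1)$ on $D$. As $f'$ is nowhere differentiable, $dq_1|_{TD}=0$. Thus $q_1$ and $p_1$ take constant values $a$ and $b$ on $D$. This is impossible, because $X_{p_1-b}(q_1-a)=-1$.

Let $N_0\subset M$ be a compact $k$-disc containing $h_0(D_0)$ for some Legendrian disc $D_0$, and let $N_1$ be a generic perturbation of $N_0$. Then $N_1$ is flexible, and by Proposition \ref{rigid} it contains no Legendrian disc. If a contact homeomorphism $h$ took $N_0$ to $N_1$, then $hh_0(D_0)$ would be flexible, contradicting Proposition \ref{rigid}.\qed

\appendix
\section{Appendix}

We prove Proposition \ref{base}. Steps I and II below follow the ideas of \cite[Theorem 4.4.1]{EM02} and \cite[Lemma 12.3.2]{EM02}. We give the details because we need arbitrary nowhere dense sets, and control of the ambient diffeomorphisms and of their supports.

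\subsection{Holonomic approximation near a nowhere dense set}

\begin{lemma}\label{hol}
Let $S\subset\R^m$ be compact and nowhere dense. Let $\sigma_\lambda$ be a smooth family of $\R^2$-valued $1$-forms, supported in a compact subset $Z$ of an open set $O$, and vanishing for $t\leq t_1$. For every $\eta>0$ there are an isotopy $h_\tau$ supported in $O$ which moves points by less than $\eta$, and a smooth family $f_\lambda:\R^m\to\R^2$ supported in $Z$ and vanishing for $t\leq t_1$, such that
\[|f_\lambda|<\eta\ \text{ everywhere},\qquad|df_\lambda-\sigma_\lambda|<\eta\ \text{ on }h_1(S).\]
\end{lemma}

\begin{proof}
The second inequality is an open condition, so it survives further small isotopies of the nowhere dense set $h_1(S)$. We may therefore treat the terms of $\sigma_\lambda$ one after another, and assume $\sigma_\lambda=b_\lambda\,dr$ in coordinates $(r,y)\in\R\times\R^{m-1}$.

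Cover $\R^{m-1}$ by the cubes of side $3/2$ with integer centres, grouped by parities as in Section \ref{S22}. Let $\{\rho_i\}$ be a periodic partition of unity, with $\rho_i$ supported in the open cubes of the $i$-th group. Choose disjoint closed intervals $I_i\subset(0,1)$, and $1$-periodic functions $\mu_i$ of mean $1$ supported in $\mathring I_i+\mathbb Z$. Put
\[\mu(r,y)=\sum_i\mu_i(r)\rho_i(y),\qquad G(r,y)=\int_0^r(1-\mu(r',y))\,dr'.\]
The function $G$ is periodic in all variables, and $\mu$ is supported in the interiors of a periodic family of disjoint boxes. Let $f_\lambda=\delta^2b_\lambda\,G(r/\delta^2,y/\delta)$. Then $f_\lambda=O(\delta^2)$ and
\[df_\lambda=\big(1-\mu(r/\delta^2,y/\delta)\big)\sigma_\lambda+O(\delta).\]
The rescaled boxes have diameter $O(\delta)$, so for small $\delta$ those which meet $Z$ lie in $O$. Each contains a ball disjoint from $S$. Expanding this ball inside the box moves $S$ off the support of the rescaled $\mu$. This defines $h_\tau$.
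\end{proof}

\subsection{Proof of Proposition \ref{base}}

Let $S$ be compact and nowhere dense in a contact submanifold $V$ of codimension two. By Lemma \ref{sum} we may assume that $V\cong\R^{2n-1}$, with coordinates $x_j$. Let $\xi_\lambda=\ker\alpha_\lambda$ and $U$ be as in Definition \ref{flex}, with $\alpha_\lambda=\alpha$ off the support and for $t$ near $0$.

By \textit{tubular charts} we mean a smooth family of embeddings $E_\lambda:V'\times D^2\to Y$ with $E_\lambda(x,0)=x$, where $V'$ is a neighbourhood of $S$ in $V$ and $D^2$ is a small disc. They give two kinds of corrections in $U$. Fix a compact set $Z\subset V'\cap U$, and a cut-off function $\zeta:D^2\to[0,1]$ with sufficiently small support, equal to $1$ near $0$.
\begin{enumerate}[label=(\roman*)]
\item Let $f_\lambda:V'\to\R^2$ be supported in $Z$ and vanish for $t$ near $0$. If $f_\lambda$ is $C^0$-small, then $(x,w)\mapsto(x,w+\zeta(w)f_\lambda(x))$ is a small correction, which takes $V'$ to the graph of $f_\lambda$.
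\item Let $h_\tau$ be a $C^0$-small isotopy of $V'$ supported in $Z$, and let $\tau(t)\in[0,1]$ vanish near $0$. Then $(x,w)\mapsto(h_{\zeta(w)\tau(t)}(x),w)$ is a small correction preserving $V'$.
\end{enumerate}
Each step below uses finitely many corrections. Their number is fixed beforehand, and each can be taken arbitrarily small.

\medskip
\textbf{Step I (making $V$ contact for all $\xi_\lambda$).} On a vector space of dimension $2n+1$, the pairs $(a,\omega)$ of a $1$-form and a $2$-form with $a\wedge\omega^n\neq0$ form an open orbit of the general linear group. So the linear equations
\[\dot\alpha_\lambda+\alpha_\lambda\circ B=0,\qquad d\dot\alpha_\lambda+d\alpha_\lambda(B\cdot,\cdot)+d\alpha_\lambda(\cdot,B\cdot)=0\]
have a solution $B_\lambda$ of least norm, which is smooth. Solve $\partial_tA_\lambda=B_\lambda A_\lambda$ with $A_{(s,0)}=\Id$. The bundle automorphisms $A_\lambda$ pull $(\alpha_\lambda,d\alpha_\lambda)$ back to $(\alpha,d\alpha)$, and equal the identity off the support and for $t$ near $0$. Extend $TV$ to a distribution $\Pi$ near $S$, and put $\Pi_\lambda=A_\lambda\Pi$. Near $S$, the form $\alpha_\lambda\wedge(d\alpha_\lambda)^{n-1}$ is non-zero on $\Pi_\lambda$.

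Fix a Riemannian metric, and measure the distance between planes of codimension two by the largest principal angle. Choose $0<\kappa<\pi/4$ such that, near $S$, this form is non-zero on every plane $\kappa$-close to $\Pi_\lambda$. Put $\Pi^l_\lambda=\Pi_{(s,tl/L)}$, with $L$ so large that $\Pi^l_\lambda$ and $\Pi^{l+1}_\lambda$ are $\kappa$-close. For $l=0,\ldots,L$ we construct arbitrarily small corrections $\theta^l_\lambda$ in $U$ such that
\[d\theta^l_\lambda(T_xV)\ \text{ is $\kappa$-close to }\ \Pi^l_\lambda(\theta^l_\lambda(x))\quad\text{for all }x\in S.\]

Start with $\theta^0_\lambda=\Id$. Given $\theta^l_\lambda$, use it to pull back the metric and $\Pi^{l+1}_\lambda$, and call the resulting distribution $\Pi'_\lambda$. Choose tubular charts whose fibres are orthogonal to $V$ in the pulled back metrics. Near $S$ the angle between $\Pi'_\lambda$ and $TV$ is less than $\pi/2$. So along $V$, in these charts, $\Pi'_\lambda$ is the graph of an $\R^2$-valued $1$-form $\sigma_\lambda$. This form vanishes near $S\setminus U$, and for $t\leq t_1$ with some $t_1>0$. Without changing it near $S$, we cut it off to have compact support in $V'\cap U$.

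Apply Lemma \ref{hol} with a fixed $O\Subset V'\cap U$, and take $\tau(t)=1$ for $t\geq t_1$. Then $|df_\lambda-\sigma_\lambda|<\eta$ on $h_{\tau(t)}(S)$ for all $\lambda$. Let $\theta'_\lambda$ be the map (ii) followed by the map (i). For $x\in S$, the plane $d\theta'_\lambda(T_xV)$ is tangent to the graph of $f_\lambda$ over $h_{\tau(t)}(x)$. As $\eta\to0$, its angle with $\Pi'_\lambda$ tends to zero uniformly. So we can put $\theta^{l+1}_\lambda=\theta^l_\lambda\theta'_\lambda$.

After applying $\theta^L_\lambda$, we may assume that all the forms $\beta_\lambda=\alpha_\lambda|_{TV}$ are contact near $S$.

\medskip
\textbf{Step II (making the induced structure constant).} The forms $\beta_\lambda$ equal $\beta=\alpha|_{TV}$ near $S\setminus U$ and for $t$ near $0$. For a new large integer $L$ put $\beta^l_\lambda=\beta_{(s,t(1-l/L))}$, so that $\beta^0_\lambda=\beta_\lambda$ and $\beta^L_\lambda=\beta$. Write
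\[\beta^{l+1}_\lambda-\beta^l_\lambda=\sum_jb_{lj}\,dx_j.\]
Near $S$ the functions $b_{lj}$, which depend on $\lambda$, are $O(1/L)$ in the $C^1$-norm. Choose $\chi(x,t)$, independent of $L$ and compactly supported in $(V\cap U)\times(0,1]$, with $\chi^2b_{lj}=b_{lj}$ near $S$. There we have
\[b_{lj}=(c^+_{lj})^2-(c^-_{lj})^2,\qquad c^\pm_{lj}=\chi\cdot\big(L^{-1/2}\pm\tfrac14L^{1/2}b_{lj}\big),\]
and $(c^\pm_{lj})^2=O(1/L)$ in the $C^1$-norm. Thus we can pass from $\beta_\lambda$ to $\beta$ by finitely many additions of terms $\pm c^2dx_j$, taken in the order of increasing $l$. For large $L$ all the intermediate forms are contact near $S$.

It remains to realize one such addition. Suppose that, near $S$, the deformation induces on $V$ the contact structures $\ker\beta'_\lambda$. The conformal symplectic normal bundle of $V$ has rank two and is trivial as a real bundle, so it is trivial. The contact neighbourhood theorem \cite[Theorem 2.5.15]{Ge08}, whose proof depends smoothly on parameters, gives tubular charts with
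\[E_\lambda^*\xi_\lambda=\ker(\beta'_\lambda+w_1dw_2-w_2dw_1).\]
Cut $c$ off inside $V'$ without changing it near $S$, and apply the correction (i) with
\[f_\lambda=\nu^{-1/2}c\cdot(\cos\nu x_j,\ \pm\sin\nu x_j),\qquad\nu\gg1.\]
Since $f_\lambda^*(w_1dw_2-w_2dw_1)=\pm c^2dx_j$, the new deformation induces $\ker(\beta'_\lambda\pm c^2dx_j)$ on $V$ near $S$.

\medskip
\textbf{Step III (the normal directions).} Now $\xi_\lambda\cap TV=\xi\cap TV$ near $S$. Lemma \ref{moser}, with $M=V$, completes the proof.\qed

\end{document}
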